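\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\usepackage{cleveref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Out}{Out}

\title[Dynamical degrees on character varieties]{Intermediate dynamical degrees of pseudo-Anosov maps on character varieties}
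\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A pseudo-Anosov map with stretch factor $\lambda$ acts on the $\SL_m(\bC)$-character variety of the surface, with first dynamical degree $\lambda$. We determine exactly when the $k$-th dynamical degree takes its largest possible value $\lambda^k$. This happens if and only if $k\le m-1$ when the invariant foliations are orientable, and if and only if $k\le\lfloor m/2\rfloor$ when they are not. The same holds for very general relative character varieties and for fully irreducible automorphisms of free groups. The proof combines the highest terms of trace functions with a non-archimedean avalanche principle. We also show by an example that the next degree is not given by the formula known for monomial maps.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

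\subsection{Background: dynamical degrees and character varieties}
A birational self-map $f$ of a $d$-dimensional variety has \emph{dynamical degrees} $\delta_0,\dots,\delta_d$. The number $\delta_k$ is the exponential growth rate of the degrees of codimension $k$ subvarieties under pull-back by $f^n$. These numbers are birational invariants, they bound the topological entropy \cite{DS}, and they satisfy $\delta_k\le\delta_1^k$.

The intermediate degrees, those with $1<k<d-1$, are known for few classes of maps. For a monomial map, $\delta_k$ is the product of the $k$ largest moduli of eigenvalues of its matrix, by Favre--Wulcan \cite{FW} and Lin \cite{Lin}. For an automorphism of a compact hyperk\"ahler manifold, Oguiso \cite{Og} proved that $\delta_k=\delta_1^k$ for all $k\le d/2$.

Mapping classes acting on character varieties resemble both classes. They are close to monomial maps at infinity, and they preserve a holomorphic symplectic form once the boundary monodromies are fixed. Their first dynamical degree is well understood. In dimension two it was computed by Iwasaki--Uehara \cite{IU} and Cantat--Loray \cite{CL}. Brown \cite{Br} and Hadari \cite{Ha} identified the algebraic entropy with the logarithm of the stretch factor, and Ishibashi--Kano \cite{IK} studied it for mutation loops of cluster varieties. To our knowledge these works leave the intermediate degrees open, including the question of how far Oguiso's formula remains true. We answer the latter question completely.

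\subsection{The range of maximal growth}
Let $\Sigma$ be a connected oriented surface of finite type with $\chi(\Sigma)<0$, closed or punctured. Put $\pi=\pi_1(\Sigma)$ and fix $m\ge2$. The character variety
\[
X=\Hom(\pi,\SL_m(\bC))/\!\!/\SL_m(\bC)
\]
is irreducible (see \cite{RBC} for closed surfaces). A \emph{relative character variety} is an irreducible component of a fibre of the map that records the characteristic polynomials of the peripheral loops. We call it \emph{very general} if those polynomials avoid a suitable countable union of proper subvarieties.

Let $\varphi$ be a pseudo-Anosov map with stretch factor $\lambda$, and let $f[\rho]=[\rho\circ\varphi_*]$. If an irreducible subvariety $Y\subset X$ is preserved by $f^r$, we put $\delta_k(f|Y)=\delta_k(f^r|Y)^{1/r}$. Define
\[
\kappa=\begin{cases}
m-1&\text{if the invariant foliations of $\varphi$ are orientable},\\
\lfloor m/2\rfloor&\text{otherwise}.
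\end{cases}
\]
Our main theorem is the following.

\begin{introthm}[Theorems \ref{thm:upper} and \ref{thm:lower}]\label{intro:main}
Let $Y$ be $X$ or a very general relative character variety. There is $\theta<1$ such that, for $1\le k\le\dim Y$,
\[
\delta_k(f|Y)=\lambda^k\quad\text{if }k\le\kappa,\qquad
\delta_k(f|Y)\le\lambda^{\kappa+\theta(k-\kappa)}<\lambda^k\quad\text{if }k>\kappa.
\]
The inequality for $k>\kappa$ holds on every irreducible subvariety of $X$ that is preserved by a power of $f$.
\end{introthm}

Thus Oguiso's formula stops at an index that depends only on $m$ and on orientability, however large the genus is. For $m\ge3$, the birational conjugacy class of $f$ detects whether the foliations are orientable. For $m=2$ the new statement is the strict inequality $\delta_2<\delta_1^2$.

\begin{introcor}[Section \ref{subsec:proofs}]\label{intro:cor}
\begin{enumerate}
\item In Theorem \ref{intro:main}, put $d=\dim Y$. For $1\le k\le d$, we have $\delta_{d-k}(f|Y)=\lambda^k$ if and only if $k\le\kappa$.
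\item Suppose that $m=2$, or that $m=3$ and the foliations are not orientable. For every ample divisor on a normal projective model of $X$, there are $C>0$ and $\lambda_0<\lambda$ such that $\deg_1(f^n)=C\lambda^n+O(\lambda_0^n)$.
\end{enumerate}
\end{introcor}

The argument also applies to free groups. Call a fully irreducible $\Phi\in\Out(F_r)$ \emph{orientable} if the edges of a train track representative can be oriented so that some power of the map sends positive edges to positive paths.

\begin{introthm}[Section \ref{subsec:proofs}]\label{intro:free}
Let $\Phi\in\Out(F_r)$, $r\ge2$, be fully irreducible with expansion factor $\lambda$. On the $\SL_m(\bC)$-character variety of $F_r$ and for $k\ge1$, we have $\delta_k=\lambda^k$ if and only if $k\le\kappa$. Here $\kappa=m-1$ if $\Phi$ is orientable, and $\kappa=\lfloor m/2\rfloor$ otherwise.
\end{introthm}

The upper bound rests on one observation. Up to an error of size $\lambda^{\theta n}$, the poles of all the functions $\tr\rho(\varphi^nw)$ are controlled by the poles of just $\kappa$ functions. These are the first $\kappa$ coefficients of the characteristic polynomial of a single curve $\varphi^n\gamma$. Since $\kappa$ functions define a map to $\bP^\kappa$, their $(\kappa+1)$-fold intersection vanishes.

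The estimate is a uniform, non-archimedean combination of two known ideas. One is the avalanche principle of Goldstein--Schlag \cite{GS}. The other is the uniform subadditive ergodic theorem for linearly repetitive systems of Damanik--Lenz \cite{DL}. The lower bound uses the uniqueness of the highest term of a trace function, a principle due to Fock--Goncharov \cite{FG}.

\subsection{Beyond the range of maximal growth}
We do not determine the exact value of $\delta_k$ for $\kappa<k<d-\kappa$. The analogy with monomial maps suggests that, for $m=2$ and orientable foliations, $\delta_2$ should be the product of the two largest moduli of eigenvalues of $\varphi$ on $H_1(\Sigma)$. This is false.

\begin{introthm}[Proposition \ref{prop:example}]\label{intro:example}
There is a pseudo-Anosov map of the four-punctured torus with orientable foliations, whose eigenvalues on $H_1$ are $\lambda=3+2\sqrt2$, $\lambda^{-1}$, $1,1,1$, and which satisfies $\lambda<7+4\sqrt3\le\delta_2<\lambda^2$ for $m=2$.
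\end{introthm}

\section{Degrees and trace functions}

\subsection{Dynamical degrees}
Let $Y\subset\bC^M$ be an irreducible affine variety of dimension $d$, with coordinates $x$ and projective closure $\overline Y$. Let $F=(F_1,\dots,F_s)$ be regular functions on $Y$. Take a smooth projective variety $Z$, with a birational morphism to $\overline Y$, on which $(1:F_1:\dots:F_s)$ is a morphism to $\bP^s$.

We write $D(F)$ for the pull-back of the hyperplane at infinity. It is effective and nef, and $D(F)^{s+1}=0$. Its coefficient along a prime divisor $E\subset Z$ is
\begin{equation}\label{eq:coefficient}
\log\max(1,|F_1|_E,\dots,|F_s|_E),\qquad\text{where }|\cdot|_E=e^{-\mathrm{ord}_E(\cdot)}.
\end{equation}
For an automorphism $f$ of $Y$, put $H=D(x)$ and $H_n=D(x\circ f^n)$. Then
\[
\deg_k(f^n)=H_n^k\cdot H^{d-k},\qquad \delta_k(f)=\lim_{n\to\infty}\deg_k(f^n)^{1/n}.
\]
The limit exists and is independent of all choices. We have $\delta_0=1$, $\delta_k(f^r)=\delta_k(f)^r$ and $\delta_k(f^{-1})=\delta_{d-k}(f)$, and $\log\delta_k$ is concave in $k$ \cite{DS,Da}.

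If $A,B$ are nef real divisors and $B-A$ is effective, which we write as $A\le B$, then
\begin{equation}\label{eq:monotone}
A^k\cdot H^{d-k}\le B^k\cdot H^{d-k}.
\end{equation}
Indeed, the difference is a sum of products of $B-A$ with nef divisors.

\begin{lem}\label{lem:count}
Let $\psi:S\to Y$ be a morphism from an irreducible variety of dimension $k$, and let $F=(F_1,\dots,F_k)$ be regular functions on $Y$. There is a constant $C$ such that, whenever $F\circ f^n\circ\psi:S\to\bC^k$ is dominant, its degree is at most $C\deg_k(f^n)$.
\end{lem}

\begin{proof}
We may assume that $\psi$ is generically finite, of degree $e$ onto the closure $W$ of its image. Choose polynomials $P_1,\dots,P_{d-k}$ such that $W$ is a component of their zero set in $Y$. Let $c$ bound the degrees of the $P_i$ and of polynomials representing the $F_i$.

For general $y\in\bC^k$, the points of $W$ with $F\circ f^n=y$ lie on no other component. So they are isolated solutions in $Y$ of the equations $P=0$, $F\circ f^n=y$. On the closure of the graph of $f^n$ in $\overline Y\times\overline Y$, these equations are $d-k$ sections of $\cO(cH)$ and $k$ sections of $\cO(cH_n)$. Both bundles are globally generated, so there are at most $c^d\deg_k(f^n)$ isolated solutions \cite[Section 12.2]{Fu}. Take $C=ec^d$.
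\end{proof}

\subsection{Trace functions and lattices}
Let $\pi$ be any group with a finite symmetric generating set $\mathcal S$, and let $X$ be its $\SL_m(\bC)$-character variety. We write $e_j(g)=\tr\Lambda^jg$.

We use two results of Procesi \cite{Pr} on generic $m\times m$ matrices indexed by $\mathcal S$.
\begin{itemize}
\item The ring generated by the traces of words is generated by the traces of a finite set $\cW$ of words.
\item The algebra generated by this ring and the matrices is a finitely generated graded module over it.
\end{itemize}
We take the functions $\tr\rho(w)$, $w\in\cW$, as the coordinates $x$ on $X$.

Over a discretely valued field $K$ with valuation ring $\cO$, the norm $\|\cdot\|$ of a vector or a matrix is the largest absolute value of an entry.

\begin{lem}\label{lem:lattice}
Let $Y\subset X$ be an irreducible subvariety. Let $E\subset Z$ be a prime divisor as above, and let $h$ be the coefficient of $H$ along $E$. There are a finite extension $K$ of $\bC(Y)$, an extension of $|\cdot|_E$ to $K$, and a representation $\rho:\pi\to\SL_m(K)$ whose character is the generic point of $Y$, such that $\log\|\rho(s)\|\le h$ for all $s\in\mathcal S$.
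\end{lem}

\begin{proof}
The representation variety surjects onto $X$. So the generic point of $Y$ lifts to a representation $\rho$ over a finite extension $K$. Extend the absolute value to $K$, and choose $\varpi\in K$ with $|\varpi|=e^{-h}$.

By Procesi's results there are finitely many words $w_i$ with the following property. For every word $w$ of length $l(w)$, we have $\rho(w)=\sum_ic_i\rho(w_i)$, where the $c_i$ are complex polynomials in $x$ of degree at most $l(w)$. In particular $|c_i|\le e^{h\,l(w)}$. Hence
\[
L=\sum_w\varpi^{l(w)}\rho(w)\cO^m
\]
is contained in a finitely generated $\cO$-module, and so is a lattice. It satisfies $\varpi\rho(s)L\subset L$ for $s\in\mathcal S$. Write $\rho$ in a basis of $L$.
\end{proof}

\section{Substitutive models}

\begin{dfn}
A \emph{substitutive model} with expansion factor $\lambda>1$ for $\Phi\in\Out(\pi)$ consists of the following data.
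\begin{enumerate}
\item A finite connected graph $\Gamma$ and an epimorphism $\pi_1(\Gamma)\to\pi$. The set of oriented edges is $\cA$, and $\bar a$ is the reverse of $a$.
\item A map $\zeta:\Gamma\to\Gamma$ that induces $\Phi$, sends vertices to vertices, and sends edges to edge paths.
\item Lengths $|a|=|\bar a|\in(0,1]$, extended additively to paths, such that $|\zeta(a)|=\lambda|a|$.
\item A subset $\cB\subset\cA$ with $\cB\cup\overline\cB=\cA$, on which $\zeta$ restricts to a primitive substitution.
\end{enumerate}
Primitive means that $\zeta(a)$ is a word in $\cB$ for each $a\in\cB$, and that for large $n$ the word $\zeta^n(a)$ contains every letter of $\cB$. The model is \emph{symmetric} if $\cB=\cA$.
\end{dfn}

\begin{lem}\label{lem:model}
Some power of a pseudo-Anosov map has a substitutive model whose expansion factor is the stretch factor of that power. The model can be taken symmetric if the foliations are not orientable. The same is true for a fully irreducible element of $\Out(F_r)$.
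\end{lem}

\begin{proof}
Regard the punctures as marked points. We use a Markov partition for $\varphi$ \cite[Expos\'e 10]{FLP}. We take it, as usual, so that the union $\partial^s$ of the stable sides of the rectangles consists of initial segments of all the stable separatrices of the singular and marked points. The same is required of the union $\partial^u$ of the unstable sides. We have $\varphi(\partial^s)\subset\partial^s$.

The vertices of $\Gamma$ are the components of $\partial^s$ with the punctures removed. They are simply connected. The edges are the rectangles, each joining its two stable sides along an unstable leaf, and $|a|$ is the unstable length, suitably scaled. The image under $\varphi$ of a generic leaf of the rectangle $a$ has its ends on $\partial^s$. It crosses a sequence of rectangles, and this sequence is $\zeta(a)$. This gives (2) and (3).

Any crossing of a loop with $\partial^u$ can be pushed along the separatrix, away from its origin, until it slides off the far end of the segment. Hence every loop is homotopic to one that avoids $\partial^u$, and so to an edge path. This gives (1).

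If the unstable foliation is orientable, pass to a power of $\varphi$ that preserves its orientation, and let $\cB$ be the set of positive edges. Otherwise the orientation double cover is connected. A power of $\varphi$ then lifts to a pseudo-Anosov map preserving the orientation of the lifted foliation, and the rectangles of the lifted partition are the elements of $\cA$. In both cases (4) holds, because the transition matrix of a Markov partition of a pseudo-Anosov map is primitive.

For a fully irreducible automorphism, take a train track representative \cite{BH} with its Perron--Frobenius lengths. Its transition matrix on unoriented edges is primitive. The transition graph on $\cA$ is a double cover of the transition graph on unoriented edges. So after passing to a power, it is either primitive or has two primitive components exchanged by reversal. The second case is the orientable one.
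\end{proof}

Given a model, let $\cL$ be the set of subwords of the words $\zeta^n(a)$, $a\in\cB$. After passing to a power we may and do assume:
\begin{equation}\label{eq:normalization}
\text{for $a\in\cB$, the word $\zeta(a)$ contains every word of $\cL$ with one or two letters.}
\end{equation}
Choose a nonempty word $\omega$ that begins with a letter $a$ and satisfies $\omega a\in\cL$. It is a closed path. For every $n\ge0$, all two-letter subwords of the \emph{cyclic} word $\zeta^n(\omega)$ belong to $\cL$.

We put $\ell=\min_a|a|$. We put $\kappa=\lfloor m/2\rfloor$ if the model is symmetric, and $\kappa=m-1$ otherwise.

\section{The upper bound}

\subsection{An avalanche principle}
Let $K$ be a discretely valued field. For $g\in\SL_m(K)$, put $u_j(g)=\log\|\Lambda^jg\|$. Write $g=k_1\mathrm{diag}(d_1,\dots,d_m)k_2$ with $k_1,k_2\in\mathrm{GL}_m(\cO)$ and $|d_1|\ge\dots\ge|d_m|$. Then $u_j(g)=\log|d_1\cdots d_j|$, and
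\begin{equation}\label{eq:u}
\begin{gathered}
u_0=u_m=0,\qquad 0\le u_j\le ju_1,\\
u_j(gg')\le u_j(g)+u_j(g'),\qquad u_j(g^{-1})=u_{m-j}(g).
\end{gathered}
\end{equation}

\begin{lem}\label{lem:avalanche}
Let $g_1,\dots,g_p\in\SL_m(K)$, with indices taken modulo $p$, and let $1\le j\le m-1$. Put $c_i=u_j(g_i)+u_j(g_{i+1})-u_j(g_ig_{i+1})$. Suppose that $G>2c$ and that for all $i$
\[
c_i\le c,\qquad 2u_j(g_i)-u_{j-1}(g_i)-u_{j+1}(g_i)\ge G.
\]
Then $\log|e_j(g_1\cdots g_p)|=\sum_i(u_j(g_i)-c_i)$.
\end{lem}

\begin{proof}
The diagonal form shows that $\Lambda^jg_i=b_i(v_iy_i^{\mathsf T}+R_i)$, where $\log|b_i|=u_j(g_i)$, $\|v_i\|=\|y_i\|=1$ and $\|R_i\|\le e^{-G}$. Since $c_i<G$, the definition of $c_i$ forces $|y_i^{\mathsf T}v_{i+1}|=e^{-c_i}$.

Expand the trace of $\prod_i(v_iy_i^{\mathsf T}+R_i)$. The term with no $R_i$ has absolute value $\prod_ie^{-c_i}$. A term with $s\ge1$ factors $R_i$ loses at most $2s$ of the pairings $y_i^{\mathsf T}v_{i+1}$. Its absolute value is therefore at most $e^{-s(G-2c)}\prod_ie^{-c_i}$, which is strictly smaller.
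\end{proof}

\subsection{A uniform dichotomy}
Fix a substitutive model satisfying \eqref{eq:normalization}. Assign a matrix $M(a)\in\SL_m(K)$ to each $a\in\cA$, with $M(\bar a)=M(a)^{-1}$, and extend $M$ multiplicatively to paths. We write $u_j(w)$ for $u_j(M(w))$, and define
\[
\nu_j(n)=\max_{a\in\cB}\frac{u_j(\zeta^n(a))}{\lambda^n|a|}.
\]
By subadditivity,
\begin{equation}\label{eq:subadd}
u_j(\zeta^n(w))\le\lambda^n|w|\,\nu_j(n)\quad\text{for every path $w$ with letters in $\cB$.}
\end{equation}
Taking $w=\zeta(a)$ shows that $\nu_j(n)$ is non-increasing in $n$. If the model is symmetric, then $\nu_j(n)=\nu_{m-j}(n)$ by \eqref{eq:u}.

The next proposition is the key step. Its constants depend neither on $K$ nor on $M$.

\begin{prop}\label{prop:dichotomy}
For every $N\ge0$, at least one of the following holds:
\begin{align}
\lambda^N\nu_1(N)&\le\frac{2m}{|\omega|}\max_{1\le j\le\kappa}\log|e_j(M(\zeta^N(\omega)))|,\label{eq:first}\\
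\lambda^N\nu_1(N)&\le m^2\nu_1(0)\Big(\lambda-\frac{\ell}{4m^3}\Big)^N.\label{eq:second}
\end{align}
\end{prop}

\begin{proof}
We may assume that $\nu_1(N)>0$. Put
\[
S_n=\sum_{j=1}^{m-1}\nu_j(n),\qquad \Delta_n=\lambda(S_n-S_{n+1}).
\]
By \eqref{eq:u}, we have $\nu_1(n)\le S_n\le m^2\nu_1(n)$.

Suppose first that $\Delta_n>\ell\nu_1(n)/(4m)$ for all $n<N$. Then $\lambda S_{n+1}\le(\lambda-\ell/(4m^3))S_n$ for all $n<N$, and \eqref{eq:second} follows.

Otherwise, fix $n<N$ such that
\begin{equation}\label{eq:stall}
\Delta:=\Delta_n\le\frac{\ell\nu_1}{4m},
\end{equation}
where from now on $\nu_j$ means $\nu_j(n)$. We prove \eqref{eq:first} in three steps.

\smallskip
\emph{Step 1: short words have almost maximal norm.} We claim that for all $j$, and all $w\in\cL$ with one or two letters,
\begin{equation}\label{eq:pinch}
|w|\nu_j-\Delta\le\lambda^{-n}u_j(\zeta^n(w))\le|w|\nu_j.
\end{equation}
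The right inequality is \eqref{eq:subadd}. For the left one, choose $a\in\cB$ attaining the maximum in $\nu_j(n+1)$. By \eqref{eq:normalization}, we can write $\zeta(a)=w'ww''$. Applying \eqref{eq:subadd} to $w'$ and $w''$ gives
\[
\lambda|a|\,\nu_j(n+1)\le\lambda^{-n}u_j(\zeta^n(w))+(\lambda|a|-|w|)\nu_j.
\]
Since $|a|\le1$ and $\lambda(\nu_j-\nu_j(n+1))\le\Delta$, the claim follows.

\smallskip
\emph{Step 2: there is a gap at an index $j\le\kappa$.} Put $G_j=2\nu_j-\nu_{j-1}-\nu_{j+1}$. Since $\nu_0=\nu_m=0$, we have
\[
\sum_{j=1}^{m-1}(m-j)G_j=m\nu_1.
\]
Hence $G_j\ge2\nu_1/m$ for some $j$. In the symmetric case $G_j=G_{m-j}$, so in both cases we can take $j\le\kappa$. For this $j$ we also have $\nu_j\ge G_j/2\ge\nu_1/m$.

\smallskip
\emph{Step 3: the gap persists.} Write $\zeta^{N-n}(\omega)=a_1\cdots a_p$, and put $g_i=M(\zeta^n(a_i))$. Every cyclically consecutive pair $a_ia_{i+1}$ lies in $\cL$. So \eqref{eq:stall} and \eqref{eq:pinch} give
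\begin{gather*}
c_i\le\lambda^n\Delta\le\lambda^n\frac{\ell\nu_1}{4m},\\
2u_j(g_i)-u_{j-1}(g_i)-u_{j+1}(g_i)\ge\lambda^n(\ell G_j-2\Delta)\ge\lambda^n\frac{3\ell\nu_1}{2m}.
\end{gather*}
Since $\nu_1\ge\nu_1(N)>0$, Lemma \ref{lem:avalanche} applies. It yields
\[
\log|e_j(M(\zeta^N(\omega)))|\ge\lambda^n\sum_i(|a_i|\nu_j-2\Delta)\ge\lambda^n\sum_i|a_i|\frac{\nu_1}{2m}=\lambda^N|\omega|\frac{\nu_1}{2m}.
\]
Using $\nu_1\ge\nu_1(N)$ again, we obtain \eqref{eq:first}.
\end{proof}

\subsection{Intersection numbers}

\begin{thm}\label{thm:upper}
Suppose that $\Phi\in\Out(\pi)$ has a substitutive model with expansion factor $\lambda$, and let $f$ be the induced automorphism of $X$. There is $\theta\in(0,1)$ such that every irreducible subvariety $Y\subset X$ preserved by a power of $f$ satisfies
\[
\delta_k(f|Y)\le\lambda^k\quad(k\le\kappa),\qquad
\delta_k(f|Y)\le\lambda^{\kappa+\theta(k-\kappa)}\quad(k>\kappa).
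\]
\end{thm}

\begin{proof}
The assertion is unchanged when $\Phi$ is replaced by a power, so we assume \eqref{eq:normalization}. Choose $\theta\in(0,1)$ with $\lambda^\theta\ge\lambda-\ell/(4m^3)$. Below, $n$ runs over the multiples of a fixed $r$ with $f^r(Y)=Y$.

Let $\gamma\in\pi$ be represented by $\omega$. On a sufficiently high model $Z$ of $Y$, put
\[
A_n=D\big(e_1(\rho(\Phi^n\gamma)),\dots,e_\kappa(\rho(\Phi^n\gamma))\big).
\]
We claim that there is a constant $C$, independent of $n$, such that
\begin{equation}\label{eq:divisors}
H_n\le C\lambda^nH,\qquad A_n\le C\lambda^nH,\qquad H_n\le C(A_n+\lambda^{\theta n}H).
\end{equation}

We check this along each prime divisor $E\subset Z$, using \eqref{eq:coefficient}. Take $h$ and $\rho$ from Lemma \ref{lem:lattice}. A fixed maximal tree of $\Gamma$ assigns an element of $\pi$ to each edge $a$, and we let $M(a)$ be its image under $\rho$. Then $\nu_1(0)\le C_1h$, where $C_1$ depends only on the model and on $\mathcal S$.

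Represent each $w\in\cW$ by a fixed closed edge path $p_w$. Then $\tr\rho(\Phi^nw)=\tr M(\zeta^n(p_w))$. By \eqref{eq:u}, both $u_1(\zeta^n(a))$ and $u_1(\zeta^n(\bar a))$ are at most $m\lambda^n\nu_1(n)$ for $a\in\cB$. Hence the coefficient of $H_n$ along $E$ is at most $C_2\lambda^n\nu_1(n)$. The same bound holds for $A_n$, after enlarging $C_2$.

Since $\nu_1(n)\le\nu_1(0)\le C_1h$, this proves the first two inequalities of \eqref{eq:divisors}. The third follows from Proposition \ref{prop:dichotomy}.

Now put $d=\dim Y$. The first inequality and \eqref{eq:monotone} give $\delta_k\le\lambda^k$ for all $k$. Let $k>\kappa$. The divisor $A_n$ is pulled back from $\bP^\kappa$, so $A_n^i=0$ for $i>\kappa$. Therefore
\begin{align*}
\deg_k(f^n)&\le C^k\sum_{i=0}^{\kappa}\binom ki\lambda^{\theta n(k-i)}A_n^i\cdot H^{d-i}\\
&\le C^k\sum_{i=0}^{\kappa}\binom kiC^i\lambda^{n(i+\theta(k-i))}H^d.
\end{align*}
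The term $i=\kappa$ has the largest exponential rate, and the theorem follows.
\end{proof}

\section{The lower bound}

\subsection{Highest terms}
Put $\kappa_0=\lfloor m/2\rfloor$. Let $T\subset\SL_m(\bC)$ be the diagonal torus, with fundamental weights $\varpi_j(t)=t_1\cdots t_j$. Let $T_0\subset T$ be the $\kappa_0$-dimensional subtorus of matrices
\[
\mathrm{diag}(t_1,\dots,t_{\kappa_0},1,t_{\kappa_0}^{-1},\dots,t_1^{-1}),
\]
where the middle entry is omitted for even $m$.

A \emph{corner minor} is a $j\times j$ minor whose rows are the first $j$ or the last $j$, and whose columns are the first $j$ or the last $j$.

\begin{lem}\label{lem:highest}
Let $W(t)=t^{\ve_1}g_1\cdots t^{\ve_N}g_N$, where $N\ge1$, $\ve_i=\pm1$, and all corner minors of each $g_i\in\SL_m(\bC)$ are nonzero. Let $N_\pm$ be the number of $i$ with $\ve_i=\pm1$.
\begin{enumerate}
\item The map $(e_j(W(t)))_{j\le\kappa_0}:T_0\to\bC^{\kappa_0}$ is dominant, of degree at least $N^{\kappa_0}$.
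\item If $N_+\ne N_-$, the map $(e_j(W(t)))_{j\le m-1}:T\to\bC^{m-1}$ is dominant, of degree at least $N^{\kappa_0}|N_+-N_-|^{m-1-\kappa_0}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $S$ be $T_0$ or $T$. Choose an injective homomorphism $L$ from the character lattice of $S$ to $\bR$ that is strictly decreasing along the diagonal entries. Minus the largest $L$-value of an exponent defines a valuation on $\bC(S)$, whose value group is isomorphic to the character lattice.

The function $e_j(W(t))$ is a sum over states, a state being a choice of a $j$-element subset of $\{1,\dots,m\}$ at each factor $t^{\ve_i}$. Exactly one state maximizes $L$. It chooses the first $j$ indices when $\ve_i=1$, and the last $j$ when $\ve_i=-1$. Its coefficient is a product of corner minors, and so is nonzero. Thus the highest exponent of $e_j(W(t))$ is
\[
N_+\varpi_j+N_-\varpi_{m-j}.
\]

If the highest exponents are linearly independent, then distinct monomials in our functions have distinct valuations. The functions are then algebraically independent, and the value group of the field they generate is spanned by these exponents. The degree of a field extension is at least the index of the value groups, so it remains to compute this index.

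On $T_0$ we have $\varpi_j=\varpi_{m-j}$, and $\varpi_1,\dots,\varpi_{\kappa_0}$ is a basis. The index is $N^{\kappa_0}$. On $T$ the index is $|\det(N_+I+N_-J)|$, where $J$ exchanges $\varpi_j$ and $\varpi_{m-j}$. The eigenvalues $1$ and $-1$ of $J$ have multiplicities $\kappa_0$ and $m-1-\kappa_0$, which gives (2).
\end{proof}

\subsection{Bending}
Return to the surface $\Sigma$. Let $\alpha$ be an essential non-peripheral simple closed curve through the base point. Call a representation $\rho$ \emph{$\alpha$-generic} if $\rho(\alpha)$ is diagonal and all corner minors of $\rho(g)$ are nonzero for every $g\in\pi\setminus\langle\alpha\rangle$.

\begin{lem}\label{lem:generic}
Every character outside a countable union of proper subvarieties of $X$ is the character of an $\alpha$-generic representation.
\end{lem}

\begin{proof}
Take a Fuchsian representation $\rho_2:\pi\to\SL_2(\bR)$ with $\rho_2(\alpha)$ diagonal. For $g\notin\langle\alpha\rangle$, the axis of $\alpha$ and its translate by $g$ have no common endpoint. So all four entries of $\rho_2(g)$ are nonzero.

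The highest and lowest weight vectors of $\Lambda^j\mathrm{Sym}^{m-1}\bC^2$ lie in one copy of $\mathrm{Sym}^{j(m-j)}\bC^2$. Hence each corner minor of $\mathrm{Sym}^{m-1}\rho_2(g)$ is a nonzero multiple of a power of an entry of $\rho_2(g)$. So $\mathrm{Sym}^{m-1}\rho_2$ is $\alpha$-generic.

Consider the pairs consisting of a representation, for which $\rho(\alpha)$ has distinct eigenvalues, and an ordered eigenbasis of $\rho(\alpha)$. They form a variety that is smooth over the irreducible variety $\Hom(\pi,\SL_m(\bC))$. So a component through $\mathrm{Sym}^{m-1}\rho_2$ dominates $X$. On this component, genericity fails only on countably many proper subvarieties.
\end{proof}

If $\rho(\alpha)$ is diagonal, we can bend $\rho$ along $\alpha$ by $t\in T$ \cite{Go}. This gives a morphism $t\mapsto[\rho_t]$ from $T$ to $X$, which does not change the peripheral conjugacy classes. Suppose that a closed curve $\beta$ meets $\alpha$ minimally, in $N\ge1$ points with signs $\ve_i$. Then $\rho_t(\beta)$ is conjugate to
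\begin{equation}\label{eq:bending}
t^{\ve_1}\rho(g_1)\cdots t^{\ve_N}\rho(g_N),
\end{equation}
where $g_i\in\pi$ is the $i$-th arc of $\beta\setminus\alpha$, closed up along $\alpha$. By minimality, $g_i\notin\langle\alpha\rangle$.

\begin{thm}\label{thm:lower}
Let $Y$ be $X$ or a very general relative character variety. Then $\delta_{\kappa_0}(f|Y)\ge\lambda^{\kappa_0}$. If $\Sigma$ has positive genus, and $\mu$ is the spectral radius of $\varphi$ on the first homology of the closed surface $\overline\Sigma$, then
\[
\delta_{m-1}(f|Y)\ge\lambda^{\kappa_0}\mu^{m-1-\kappa_0}.
\]
\end{thm}

\begin{proof}
We pass to a power so that $f(Y)=Y$. Let $\alpha,\beta$ be essential non-peripheral simple closed curves.

A proper subvariety of $X$ contains no component of a general fibre of the peripheral map. By Lemma \ref{lem:generic}, the variety $Y$ therefore contains the character of an $\alpha$-generic representation $\rho$. In the relative case we choose this character on no other component of the fibre. Then the irreducible family $[\rho_t]$ lies in $Y$.

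Apply Lemma \ref{lem:highest} to the word \eqref{eq:bending} for the curve $\varphi^n(\beta)$. Here $N$ is the geometric intersection number of $\alpha$ and $\varphi^n(\beta)$. It is asymptotic to a positive multiple of $\lambda^n$ \cite[Expos\'e 12]{FLP}. Lemma \ref{lem:count}, with $S=T_0$ and $F_j=e_j(\rho(\beta))$, gives the first inequality.

The difference $N_+-N_-$ is, up to sign, the algebraic intersection number $\alpha\cdot\varphi^n(\beta)$. Non-separating simple closed curves span $H_1(\overline\Sigma)$, and the intersection form on it is non-degenerate. So we can choose $\alpha,\beta$ with $\limsup_n|\alpha\cdot\varphi^n(\beta)|^{1/n}=\mu$. Lemma \ref{lem:count} with $S=T$ gives the second inequality.
\end{proof}

\subsection{Proofs of the main results}\label{subsec:proofs}

\begin{proof}[Proof of Theorem \ref{intro:main}]
The upper bounds follow from Lemma \ref{lem:model} and Theorem \ref{thm:upper}.

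If the foliations are orientable, they are given by closed $1$-forms on $\overline\Sigma$. One of these forms gives a nonzero cohomology class with eigenvalue $\pm\lambda$, so $\mu\ge\lambda$. Hence in both cases Theorem \ref{thm:lower} gives $\delta_\kappa\ge\lambda^\kappa$. By log-concavity, $\delta_k^{1/k}$ is non-increasing in $k$. So $\delta_k\ge\lambda^k$ for all $k\le\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro:cor}]
The maps $\varphi$ and $\varphi^{-1}$ have the same stretch factor and the same pair of foliations. So (1) follows from $\delta_{d-k}(f)=\delta_k(f^{-1})$.

In (2) we have $\kappa=1$, hence $\delta_2<\delta_1^2$. Dang--Favre \cite[Theorem 1]{DF} proved that every dominant rational self-map of a normal complex projective variety with $\delta_2<\delta_1^2$ satisfies $\deg_1(f^n)=C\delta_1^n+O(\lambda_0^n)$, for some $C>0$ and $\lambda_0<\delta_1$.
\end{proof}

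\begin{proof}[Proof of Theorem \ref{intro:free}]
The upper bounds again follow from Lemma \ref{lem:model} and Theorem \ref{thm:upper}.

For the lower bound, orient the edges of the train track graph, using $\cB$ in the orientable case. Assign to each positive edge $a$ the matrix $P_a\,t\,Q_a$, where $P_a,Q_a\in\SL_m(\bC)$ are general. This defines a morphism $T\to X$.

By the train track property, $\zeta^n(\omega)$ is cyclically reduced. Its number $N$ of letters is comparable to $\lambda^n$. Its matrix is conjugate to a word as in Lemma \ref{lem:highest}. Each $g_i$ is of the form $Q_aP_b$ or $P_a^{-1}Q_b^{-1}$, or else of the form $Q_aQ_b^{-1}$ or $P_a^{-1}P_b$ with $a\ne b$. These finitely many matrices are general, so their corner minors are nonzero. In the orientable case $N_-=0$.

Lemmas \ref{lem:count} and \ref{lem:highest} now give $\delta_\kappa\ge\lambda^\kappa$, and log-concavity finishes the proof.
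\end{proof}

\section{An example beyond the range of maximal growth}

Let $\Sigma$ be the torus $\bR^2/\bZ^2$, punctured at its four $2$-torsion points. Let $\alpha_1,\alpha_2$ and $\beta_1,\beta_2$ be the cores of its horizontal and vertical cylinders, oriented so that $\alpha_i\cdot\beta_j=1$. Put
\[
\varphi=T_{\alpha_1}T_{\alpha_2}T_{\beta_1}^{-1}T_{\beta_2}^{-1},
\]
where the twist $T_c$ acts on homology by $z\mapsto z+(c\cdot z)c$.

This class is represented by the linear map $\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)$, which fixes the punctures. So it is pseudo-Anosov, with orientable foliations and $\lambda=3+2\sqrt2$. Its eigenvalues on $H_1(\Sigma)$ are $\lambda,\lambda^{-1},1,1,1$.

\begin{prop}\label{prop:example}
On the $\SL_2(\bC)$-character variety of $\Sigma$, we have $7+4\sqrt3\le\delta_2(f)<\lambda^2$.
\end{prop}

\begin{proof}
The upper bound is Theorem \ref{intro:main}. For the lower bound, let
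\[
(\ve_{ij})=\begin{pmatrix}1&1\\1&-1\end{pmatrix}.
\]
The graph $\bigcup_i\alpha_i\cup\bigcup_j\beta_j$ is a spine of $\Sigma$. Take two copies of each of the four curves. Over the crossing of $\alpha_i$ and $\beta_j$, join the copies straight if $\ve_{ij}=1$ and crosswise if $\ve_{ij}=-1$. This defines a connected double cover $\widetilde\Sigma$, with deck transformation $\tau$.

Let $\tilde\alpha_i,\tilde\beta_j$ be the first copies, and put $a_i=\tilde\alpha_i-\tau\tilde\alpha_i$ and $b_j=\tilde\beta_j-\tau\tilde\beta_j$. Then $a_i\cdot b_j=2\ve_{ij}$. The two multitwists lift to the cover. The lift of $T_{\alpha_1}T_{\alpha_2}$ fixes $a_i$ and sends $b_j$ to $b_j+\sum_i\ve_{ij}a_i$. The lift of $T_{\beta_1}^{-1}T_{\beta_2}^{-1}$ fixes $b_j$ and sends $a_i$ to $a_i+\sum_j\ve_{ij}b_j$.

The matrix $(\ve_{ij})$ is $\sqrt2$ times an orthogonal matrix. Hence the lift $\tilde\varphi$ satisfies
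\[
a_i\cdot\tilde\varphi^n(\tilde\beta_j)=\tfrac12\,a_i\cdot\tilde\varphi^n(b_j)=w_n\ve_{ij},
\]
where $w_n$ is the lower right entry of $\left(\begin{smallmatrix}3&\sqrt2\\\sqrt2&1\end{smallmatrix}\right)^n$. This entry is comparable to $(2+\sqrt3)^n$.

For $s\in(\bC^*)^2$, define a character of $H_1(\widetilde\Sigma)$ by $\chi_s(c)=s_1^{a_1\cdot c}s_2^{a_2\cdot c}$. It is inverted by $\tau$ and is trivial on $\tau$-invariant classes. So the induced representation of $\pi$ has as its determinant the sign character of the cover. Since $\pi$ is free, this sign character has a square root $\xi$. Then $\psi(s)=[\xi\otimes\mathrm{Ind}\,\chi_s]$ is a morphism from $(\bC^*)^2$ to $X$.

Up to nonzero constants, the traces of $\varphi^n(\beta_1)$ and $\varphi^n(\beta_2)$ at $\psi(s)$ are
\[
(s_1s_2)^{w_n}+(s_1s_2)^{-w_n}\qquad\text{and}\qquad(s_1/s_2)^{w_n}+(s_1/s_2)^{-w_n}.
\]
These two functions define a map of degree $8w_n^2$. By Lemma \ref{lem:count}, $\delta_2(f)\ge(2+\sqrt3)^2=7+4\sqrt3$.
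\end{proof}

\end{document}
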